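\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}{Claim}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\begin{document}

\title[Complete intersections and Watanabe's Conjecture]
{Hilbert series of complete intersections and Watanabe's Conjecture}
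\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an equicharacteristic local complete intersection of dimension $d$, codimension $h$ and multiplicity $e$, and set $b=e^{1/h}$. We prove that the Hilbert series of $R$ is at most $(1-z^b)^h/(1-z)^{h+d}$ for $0<z<1$, and that $e_1(R)\geq he(b-1)/2$. Both inequalities have refinements with unequal exponents, in which equality forces the associated graded ring to be a complete intersection. We deduce Watanabe's conjecture that a canonical complete intersection singularity has multiplicity at most $2^{d-1}$, together with Shibata's stronger conjecture for log canonical singularities. We also prove a form of Sally's conjecture for complete intersections: if $e$ exceeds the product of the orders of the equations by at most two, then the associated graded ring has depth at least $d-1$.
\end{abstract}

\maketitle

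\section{Introduction}

A Noetherian local ring $(R,\m)$ is a \emph{complete intersection of codimension $h$} if its completion is the quotient of a regular local ring $(Q,\n)$ by a regular sequence $f_1,\dots,f_h\in\n^2$. When the initial forms of the $f_i$ are again a regular sequence, their degrees determine the Hilbert function of $R$. Otherwise the associated graded ring $G=\gr_\m(R)$ need not be Cohen-Macaulay, and its Hilbert function is poorly understood. Macaulay described it for Artinian rings with $h=2$ \cite{M}. There are partial results for curves with $h=2$ \cite{ERV} and for Artinian rings with $h=3$ \cite{JMR}.

For a Cohen-Macaulay ring of dimension $d$, one usually studies $G$ by comparing the multiplicity $e$ with the embedding codimension $h$, the first Hilbert coefficient $e_1$, or the index of nilpotency $s$, which is the socle degree of an Artinian reduction. Sally proved that $G$ is Cohen-Macaulay if $e=h+1$ \cite{S1}, or if $R$ is Gorenstein and $e\leq h+3$ \cite{S3}. \emph{Sally's conjecture} \cite{S4}, proved by Rossi-Valla \cite{RV1} and Wang \cite{Wa}, states that $\depth G\geq d-1$ if $e=h+2$. The \emph{stretched} rings are those for which $s$ takes its largest possible value $e-h$. Their theory was begun by Sally \cite{S2}, extended to $\m$-primary ideals by Rossi and Valla \cite{RV2}, and to ideals of any height by Mantero and Xie \cite{MX}. None of these results applies to the maximal ideal of a complete intersection with $h\geq3$. Indeed, such a ring has $e\geq 2^h$, and its Artinian reductions have Hilbert function at least $\binom h2$ in degree two.

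The opposite question is how large $e$ can be when $s$ or $e_1/e$ is small. Counting monomials gives $e\leq\binom{h+s}{s}$. Bounds of this type hold for $F$-rational, $F$-pure, rational and Du Bois singularities \cite{HW}, \cite{P}, and there is a version in terms of $e_1/e$ \cite[Proposition~A.1]{Ha}. Much more was expected for complete intersections. Watanabe proved that $e\leq 2^{d-1}$ for complete intersections which are abelian quotient singularities \cite{W}. \emph{Watanabe's conjecture} predicts the same bound for all canonical complete intersection singularities. Shibata conjectured, more precisely, that $e\leq 2^{d-\lceil\lct(\m)\rceil}$ in the log canonical case, and specified when equality should hold. He proved this for canonical singularities of dimension at most $32$ \cite{Sh1} and for abelian quotients \cite{Sh2}. Both conjectures are stated in the introduction of \cite{Sh2}.

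Our main result (Theorem \ref{main}) constrains the Hilbert series of every equicharacteristic complete intersection. We replace the degrees of the equations by a \emph{degree sequence}, consisting of real numbers $b_1\leq\dots\leq b_h$ with product $e$. One may always take $b_1=\dots=b_h=e^{1/h}$. We prove that
\[
HS_R(z)\leq\frac{\prod_{i=1}^h(1-z^{b_i})}{(1-z)^{h+d}}\quad(0<z<1),
\qquad\qquad e_1(R)\geq\frac e2\sum_{i=1}^h(b_i-1),
\]
and that equality holds in either formula exactly when $G$ is a complete intersection of degrees $b_1,\dots,b_h$. The first formula compares values of functions, not coefficients. It follows that
\[
e\leq(1+s/h)^h\leq 2^s
\]
(Corollary \ref{nil}), and this yields the conjectures of Watanabe and Shibata in all dimensions (Theorem \ref{wat}). The bound $e\leq(1+s/h)^h$ is also the case of the maximal ideal of a regular ring in a question raised in \cite{HMTW} and \cite{HTW}. It only concerns the point where the Hilbert function of an Artinian reduction ends, whereas Theorem \ref{main} controls how that function is distributed.

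Our second result (Theorem \ref{sally}) is Sally's conjecture in the form suited to complete intersections. If $a_i$ is the order of $f_i$, the least possible multiplicity is $a_1\cdots a_h$. We show that $G$ is Cohen-Macaulay if $e\leq a_1\cdots a_h+1$, and that $\depth G\geq d-1$ if $e=a_1\cdots a_h+2$.

As in \cite{MX}, we work with general elements and specialization. They reduce Theorem \ref{main} to an Artinian ring of positive characteristic lying on a reduced curve. Each branch of the curve gives a concave function on an orthant, and the Frobenius map compares the Hilbert function with the values of these functions on the unit cube (Theorem \ref{concave}). An inequality between integrals then completes the proof. Several ingredients have precedents. The use of initial ideals and convexity goes back to de Fernex-Ein-Musta\c t\u a \cite{dFEM}, and our functions are variants of the Newton-Okounkov bodies of \cite{C} and \cite{KK}. Ratios of mixed multiplicities were used by Demailly and Pham \cite{DP} to bound log canonical thresholds; see also \cite{B}. Lengths modulo sums of ordinary and Frobenius powers were studied by Taylor \cite{Ta}, and Frobenius is used to dilate Hilbert functions in \cite{DH}.

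Section 2 introduces degree sequences and carries out the reduction to positive characteristic. Section 3 contains the construction of the concave functions and the integral inequality. In Section 4 we prove the two main theorems and the conjectures of Watanabe and Shibata.

\section{Degree sequences: basic properties}

We write $\lambda$ for length. For a Noetherian local ring $(S,\n)$ we set $HF_S(j)=\lambda(\n^j/\n^{j+1})$ and
\[
HS_S(z)=\sum_{j\geq0}HF_S(j)z^j=\frac{\chi(z)}{(1-z)^{\dim S}},\qquad e(S)=\chi(1),\qquad e_1(S)=\chi'(1).
\]
If $S$ is Artinian, then $e_1(S)=\sum_j j\,HF_S(j)=\sum_{j\geq1}\lambda(\n^j)$. By convention $\n^j=S$ for $j\leq0$.

Throughout, $(R,\m)$ is a complete intersection containing a field, of dimension $d$, codimension $h\geq1$ and multiplicity $e$, and $G=\gr_\m(R)$. Completing $R$ and enlarging its residue field changes $G$ only by an extension of the ground field. In statements about $G$ and $HS_R$ we therefore assume
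\[
R=Q/\fa,\qquad Q=k[\![y_1,\dots,y_n]\!],\qquad n=h+d,\qquad \fa\subseteq\n^2,
\]
where $k$ is algebraically closed and $\n$ is the maximal ideal of $Q$.

We begin with a standard lemma, in the spirit of \cite{Si}.

\begin{Lemma}\label{cut}
Let $(S,\n)$ be a Noetherian local ring of dimension $\delta\geq1$. Let $f\in\n^a$ satisfy $\dim S/fS=\delta-1$, and let $f^*$ be its class in $\n^a/\n^{a+1}$.
\begin{itemize}
\item[(a)] $HS_{S/fS}(z)\geq(1-z^a)HS_S(z)$ for $0<z<1$. If equality holds for one such $z$, it holds for all.
\item[(b)] $e(S/fS)\geq a\,e(S)$.
\item[(c)] If $\gr_\n(S)$ is Cohen-Macaulay and equality holds in $($b$)$, then $f^*$ is regular on $\gr_\n(S)$ and $\gr_\n(S/fS)=\gr_\n(S)/(f^*)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Set $c_j=\lambda((\n^{j+1}:f)/\n^{j+1-a})$. Then
$\lambda(S/(\n^{j+1},f))=\lambda(S/\n^{j+1})-\lambda(S/\n^{j+1-a})+c_j$, that is,
\[
HS_{S/fS}(z)=(1-z^a)HS_S(z)+(1-z)\sum_jc_jz^j .
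\]
This gives (a). It also gives $e(S/fS)=a\,e(S)+\lim_{z\to1}(1-z)^\delta\sum_j c_jz^j$, whence (b). For (c), note that $c_j\geq\lambda([0:f^*]_{j-a})$. A nonzero homogeneous ideal of $\gr_\n(S)$ is a module of dimension $\delta$, so the limit vanishes only if $0:f^*=0$. The surjection $\gr_\n(S)/(f^*)\to\gr_\n(S/fS)$ is then bijective by (a).
\end{proof}

Suppose $f_1,\dots,f_h$ generate $\fa$ and have orders $a_1,\dots,a_h$. Applying Lemma \ref{cut} repeatedly, we obtain the classical lower bounds
\begin{equation}\label{lower}
HS_R(z)\geq\frac{\prod_i(1-z^{a_i})}{(1-z)^n}\quad(0<z<1),\qquad e\geq a_1\cdots a_h .
\end{equation}
Moreover, if $e=a_1\cdots a_h$, then the initial forms of the $f_i$ are a regular sequence and define $G$. To bound $HS_R$ from above we need different exponents.

\begin{Definition}\label{def}
A sequence of real numbers $0<b_1\leq\dots\leq b_h$ is a {\rm degree sequence} of $R$ if $b_1\cdots b_h=e$ and $\fa$ has generators $f_1,\dots,f_h$ such that
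\[
e(Q/(f_1,\dots,f_i))\leq b_1\cdots b_i\qquad\text{for }1\leq i\leq h .
\]
\end{Definition}

If $G$ is a complete intersection of degrees $a_1\leq\dots\leq a_h$, then lifting its equations to $\fa$ shows that $a_1,\dots,a_h$ is a degree sequence. In general, degree sequences are provided by mixed multiplicities.

\begin{Proposition}\label{exist}
Let $P$ be the quotient of $Q$ by $d$ linear forms that generate a minimal reduction of $\m$. Let $\mu_i$ be the mixed multiplicity of $i$ copies of $\fa P$ and $h-i$ copies of $\n P$. Then both
\[
\frac{\mu_1}{\mu_0},\ \frac{\mu_2}{\mu_1},\ \dots,\ \frac{\mu_h}{\mu_{h-1}}\qquad\text{and}\qquad e^{1/h},\ \dots,\ e^{1/h}
\]
are degree sequences of $R$.
\end{Proposition}

\begin{proof}
We have $\mu_0=1$ and $\mu_h=\lambda(P/\fa P)=e$. General elements $f_1,\dots,f_h$ of $\fa$ generate $\fa$, and they satisfy $e(P/(f_1,\dots,f_i)P)=\mu_i$ by the theorem of Risler and Teissier \cite[Section~17.4]{SH}. Hence $e(Q/(f_1,\dots,f_i))\leq\mu_i$ by Lemma \ref{cut}(b). The inequalities $\mu_i^2\leq\mu_{i-1}\mu_{i+1}$ of Teissier and Rees-Sharp \cite[Section~17.7]{SH} say that the ratios $\mu_i/\mu_{i-1}$ are non-decreasing. In particular $\mu_i\leq e^{i/h}$. Both assertions follow.
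\end{proof}

\begin{Example}\label{ex}
Let $R=k[\![t^6,t^7,t^{15}]\!]=k[\![x,y,w]\!]/(xw-y^3,\,w^2-x^5)$. Both equations have order $2$, while $2,3$ is a degree sequence. The Hilbert function is $1,3,4,5,5,6,6,\dots$, so for $0<z<1$
\[
(1+z)^2\ <\ (1-z)HS_R(z)=1+2z+z^2+z^3+z^5\ <\ (1+z)(1+z+z^2).
\]
The ring $G$ is not Cohen-Macaulay, because the parameter $x^*$ annihilates $w^*$.
\end{Example}

The next lemma will settle the cases of equality.

\begin{Lemma}\label{rigid}
Let $b_1,\dots,b_h$ be a degree sequence of $R$. If $(1-z)^nHS_R(z)=\prod_i(1-z^{b_i})$ for all $0<z<1$, then the $b_i$ are integers and $G$ is a complete intersection of degrees $b_1,\dots,b_h$.
\end{Lemma}

\begin{proof}
The product is a polynomial. If some $b_i$ were not an integer, the least such $b_i$ would occur in its expansion as an exponent with negative coefficient. This is impossible, since distinct real powers of $z$ are linearly independent.

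Let $R_i=Q/(f_1,\dots,f_i)$, with the $f_i$ as in Definition \ref{def}. We show by induction on $i\geq0$ that $\gr_\n(R_i)$ is a complete intersection of degrees $b_1,\dots,b_i$. Assume this for $i-1$. Then $HS_{R_{i-1}}$ and $HS_R$ agree in degrees less than $b_i$, so the surjection $\gr_\n(R_{i-1})\to G$ is bijective in those degrees. Hence the image of $f_i$ lies in $\n^{b_i}R_{i-1}$. Since $e(R_i)\leq b_1\cdots b_i=b_i\,e(R_{i-1})$, parts (b) and (c) of Lemma \ref{cut} complete the induction.
\end{proof}

We close this section by passing to an Artinian ring of positive characteristic.

\begin{Lemma}\label{spec}
Let $b_1,\dots,b_h$ be a degree sequence of $R$. There are a minimal reduction $J$ of $\m$, a field $K$ of positive characteristic, and a system of parameters $x_1,\dots,x_h$ of $P=K[y_1,\dots,y_h]_{(y)}$ such that the rings $P_i=P/(x_1,\dots,x_i)$ satisfy:
\begin{itemize}
\item[(a)] $P_h$ and $R/J$ have the same Hilbert function;
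\item[(b)] $e(P_i)\leq b_1\cdots b_i$ for $0\leq i\leq h$;
\item[(c)] $P_{h-1}$ is reduced.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $R_i=Q/(f_1,\dots,f_i)$ as above. After a general linear change of coordinates, $y_{i+1},\dots,y_n$ generate a minimal reduction of the maximal ideal of $R_i$ for every $i$. Put $J=(y_{h+1},\dots,y_n)R$ and set $y_{h+1}=\dots=y_n=0$. As $R_i$ is Cohen-Macaulay, the ideal
\[
\fb_i=(f_1,\dots,f_i,y_{i+1},\dots,y_h)\subseteq k[\![y_1,\dots,y_h]\!]
\]
has colength $e(R_i)\leq b_1\cdots b_i$. Choose $N$ with $(y)^N\subseteq\fb_i$ for all $i$. By Nakayama's Lemma, deleting the terms of degree greater than $N$ from $f_1,\dots,f_h$ changes no $\fb_i$. So we may assume the $f_i$ are polynomials.

The numbers $\dim_k k[y]/(\fb_i+(y)^j)$ are coranks of matrices whose entries are $0$, $1$ or coefficients of $f_1,\dots,f_h$. If $k$ has characteristic zero, let $\Lambda\subseteq k$ be the $\mathbb Z$-algebra generated by these coefficients. Reduction modulo a maximal ideal of $\Lambda$ that avoids finitely many nonzero minors preserves these numbers for all $i$ and all $j\leq N+1$. Their values at $j=N$ and $j=N+1$ agree. By Nakayama's Lemma, the Hilbert functions at the origin of the quotients by the $\fb_i$ are therefore preserved. Thus we may assume the coefficients lie in a field $k_0$ of positive characteristic.

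Let $T=(T_{il})$ be an $h\times h$ matrix of variables, $K=k_0(T)$, and $x_i=\sum_lT_{il}f_l$. Then $(x_1,\dots,x_h)P=(f_1,\dots,f_h)P$, which gives (a). Coranks cannot decrease when $T$ is specialized to the identity matrix. Hence
\[
e(P_i)\leq\lambda(P/(x_1,\dots,x_i,y_{i+1},\dots,y_h))\leq b_1\cdots b_i .
\]
Finally, $P_{h-1}$ is a localization of $k_0[y,T]/(x_1,\dots,x_{h-1})$. After inverting $f_l$ one can solve for $T_{1l},\dots,T_{h-1,l}$, and this ring becomes a localization of a polynomial ring. A minimal prime of $P_{h-1}$ does not contain all the $f_l$. So $P_{h-1}$ is generically reduced. Being Cohen-Macaulay, it is reduced.
\end{proof}

\section{Structure of Artinian complete intersections}

In this section $K$ is a field of characteristic $p>0$, the ring $P=K[y_1,\dots,y_h]_{(y)}$ has maximal ideal $\n$, and $\q=(x_1,\dots,x_h)$ is a parameter ideal. We set
\[
P_i=P/(x_1,\dots,x_i),\qquad A=P_h,\qquad e=\lambda(A),
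\]
and we assume that $D=P_{h-1}$ is reduced. The letter $q$ denotes a power of $p$.

Let $\Omega=\mathbb R_{\geq0}^h$ and $C=[0,1]^h$, and write $|u|=u_1+\dots+u_h$. For $0\leq i\leq h-1$, the face
\[
\Omega_i=\{u\in\Omega\mid u_1=\dots=u_i=0\}
\]
carries the Lebesgue measure of dimension $h-i$. A function $\varphi$ on $\Omega$ is \emph{homogeneous} if $\varphi(tu)=t\varphi(u)$ for all $t>0$. We encode the Hilbert function of $A$ by
\[
\Phi(t)=\sum_{l\geq0}HF_A(l)\,\vol\{u\in C\mid l+|u|\leq t\}.
\]

\begin{Lemma}\label{frob}
For $t\geq0$ one has $\displaystyle\Phi(t)=\lim_{q\to\infty}q^{-h}\lambda\bigl(P/(\n^{\lceil tq\rceil}+\q^{[q]})\bigr)$.
\end{Lemma}

\begin{proof}
Let $\q^*\subseteq K[y]$ be the ideal of initial forms of $\q$. Clearly $(\q^*)^{[q]}\subseteq(\q^{[q]})^*$. Frobenius is flat on $P$ and on $K[y]$, so both ideals have colength $q^he$, and they are equal. Apply the Frobenius functor to a graded composition series of $K[y]/\q^*$. Each factor $K(-l)$ becomes $(K[y]/(y_1^q,\dots,y_h^q))(-ql)$. Hence
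\[
\lambda\bigl(P/(\n^N+\q^{[q]})\bigr)=\sum_lHF_A(l)\cdot\#\{\gamma\in\{0,\dots,q-1\}^h\mid ql+|\gamma|<N\}.
\]
Take $N=\lceil tq\rceil$, divide by $q^h$, and let $q\to\infty$.
\end{proof}

The following theorem is the link between the Hilbert function of $A$ and the multiplicities of the rings $P_i$.

\begin{Theorem}\label{concave}
There are positive integers $w_1,\dots,w_r$ with sum $e$ and concave homogeneous functions $\varphi_1,\dots,\varphi_r:\Omega\to\mathbb R_{\geq0}$ such that
\begin{itemize}
\item[(a)] $\displaystyle\sum_jw_j\int_{\Omega_i}\exp(-\varphi_j)\leq e(P_i)$ for $0\leq i\leq h-1$;
\item[(b)] $\displaystyle\Phi(t)\leq\Psi(t):=\sum_jw_j\vol\{u\in C\mid\varphi_j(u)\leq t\}$ for every $t\geq0$.
\end{itemize}
\end{Theorem}

\begin{proof}
We first express lengths over $P$ as sums of lengths over $D$. For an ideal $I$ of $P$ and $\alpha\in\N^{h-1}$, define ideals $I_i\subseteq P_i$ by
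\[
I_0=I,\qquad I_i=(I_{i-1}:_{P_{i-1}}x_i^{\alpha_i})P_i\quad(1\leq i\leq h-1),
\]
and set $I[\alpha]=I_{h-1}\subseteq D$. The ideal $I[\alpha]$ contains $ID$, grows with $I$ and with each $\alpha_i$, and equals $D$ if $x_1^{\alpha_1}\cdots x_{h-1}^{\alpha_{h-1}}\in I$. Also,
\begin{equation}\label{mult}
I[\alpha]\cdot I'[\alpha']\subseteq(II')[\alpha+\alpha'] .
\end{equation}
Suppose $I$ has finite colength. The $x_1$-adic filtration of $P/I$ has factors $P_1/(I:x_1^a)P_1$, for $a\geq0$. Iterating, we obtain for $0\leq i\leq h-1$
\begin{equation}\label{sum}
\lambda(P_i/IP_i)=\sum_{\alpha\,:\,\alpha_1=\dots=\alpha_i=0}\lambda(D/I[\alpha]).
\end{equation}

The normalization $\overline D$ of $D$ is a finite $D$-module. Its localizations $V_1,\dots,V_r$ at its maximal ideals are discrete valuation rings. Let $v_j$ be the valuation of $V_j$, scaled so that $v_j(x_h)=1$, and let $w_j=\lambda_D(V_j/x_hV_j)$. Since $\overline D/D$ has finite length, $\sum_jw_j=\lambda(D/x_hD)=e$.

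\begin{Claim}\label{C1}
There is a constant $\kappa$ such that $|\lambda(D/M)-\sum_jw_jv_j(M)|\leq\kappa$ for every ideal $M$ of $D$ of finite colength.
\end{Claim}

Indeed, $\sum_jw_jv_j(M)=\lambda_D(\overline D/M\overline D)$. Choose a nonzerodivisor $c$ with $c\overline D\subseteq D$ and set $\kappa=\lambda_D(\overline D/c\overline D)$. From $cM\overline D\subseteq M\subseteq M\overline D$ we get
\[
\lambda(D/M)\leq\lambda_D(\overline D/cM\overline D)=\lambda_D(\overline D/M\overline D)+\kappa
\]
and $\lambda_D(\overline D/M\overline D)\leq\lambda_D(\overline D/M)\leq\lambda(D/M)+\kappa$. This proves the claim.

For $u\in\Omega$, let $\lfloor u'\rfloor=(\lfloor u_1\rfloor,\dots,\lfloor u_{h-1}\rfloor)$ and
\[
\nu_j(u)=\sup\{N\in\N\mid v_j(\n^N[\lfloor u'\rfloor])\leq u_h\}\in\N\cup\{\infty\}.
\]
Since $\n^N[\alpha]$ decreases with $N$,
\begin{equation}\label{under}
\nu_j(u)<N\iff u_h<v_j(\n^N[\lfloor u'\rfloor]).
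\end{equation}
Thus $\nu_j$ is a Borel function, non-decreasing in each variable, with $\nu_j(0)=0$. By \eqref{mult} it is superadditive. In particular $\nu_j(tu)\geq\lfloor t/t_0\rfloor\nu_j(t_0u)$ for $t\geq t_0>0$, and therefore
\[
\varphi_j(u):=\lim_{t\to\infty}\frac{\nu_j(tu)}t=\sup_{t>0}\frac{\nu_j(tu)}t
\]
exists in $[0,\infty]$. The function $\varphi_j$ is homogeneous, non-decreasing and superadditive, hence concave, and $\varphi_j\geq\nu_j$. We show at the end that it is finite.

(a) Apply \eqref{sum} to $I=\n^N$. Since $\n^N[\alpha]=D$ when $\alpha_1+\dots+\alpha_{h-1}\geq N$, only $O(N^{h-1-i})$ terms are nonzero. By Claim \ref{C1} and \eqref{under},
\[
\lambda(P_i/\n^NP_i)=\sum_jw_j\vol\{u\in\Omega_i\mid\nu_j(u)<N\}+O(N^{h-1-i}).
\]
The set on the right contains $N\cdot\{u\in\Omega_i\mid\varphi_j(u)<1\}$. Dividing by $N^{h-i}$ and letting $N\to\infty$ gives
\[
\sum_jw_j\vol\{u\in\Omega_i\mid\varphi_j(u)<1\}\leq\frac{e(P_i)}{(h-i)!}.
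\]
By homogeneity, $\int_{\Omega_i}\exp(-\varphi_j)$ is $(h-i)!$ times the $j$-th volume. This proves (a).

(b) Let $N=\lceil tq\rceil$ and $I=\n^N+\q^{[q]}$. Then $I[\alpha]=D$ if some $\alpha_i\geq q$, and $I[\alpha]\supseteq\n^N[\alpha]+x_h^qD$ for all $\alpha$. By \eqref{sum}, Claim \ref{C1} and \eqref{under},
\begin{align*}
\lambda(P/I)&\leq\sum_jw_j\sum_{\alpha\in\{0,\dots,q-1\}^{h-1}}\min\{v_j(\n^N[\alpha]),q\}+\kappa q^{h-1}\\
&=q^h\sum_jw_j\vol\{u\in C\mid\nu_j(qu)<tq\}+\kappa q^{h-1}.
\end{align*}
If $\nu_j(qu)<tq$ for infinitely many $q$, then $\varphi_j(u)\leq t$. Since $C$ has finite measure, the upper limit of the $j$-th volume is at most $\vol\{u\in C\mid\varphi_j(u)\leq t\}$. Now (b) follows from Lemma \ref{frob}.

Finally, suppose $\varphi_j$ is infinite at some point. Being homogeneous and non-decreasing, it is then infinite on the interior of $\Omega$. For large $t$, (b) gives $e=\Phi(t)\leq e-w_j$, a contradiction.
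\end{proof}

Part (a) of Theorem \ref{concave} concerns the faces of the orthant, while part (b) concerns the cube. To pass from one to the other we use a case of the cut criterion of Karlin and Novikoff \cite{KN}. We write $\E$ for expectation.

\begin{Lemma}\label{cx}
Let $U$ be a random variable with density proportional to $\exp(-au)$ on $[0,1]$, where $a\geq0$. Let $Y$ be exponentially distributed, with $\E Y=\E U$. Then $\E F(U)\leq\E F(Y)$ for every convex function $F:[0,\infty)\to\mathbb R$.
\end{Lemma}

\begin{proof}
One has
\begin{equation}\label{mean}
\E U=\frac12\ \text{ if }a=0,\qquad a\,\E U=1-\frac a{\exp(a)-1}\ \text{ if }a>0.
\end{equation}
So the rate $1/\E U$ of $Y$ exceeds $a$. Let $\rho$ and $\sigma$ be the densities of $U$ and $Y$. Then $\rho/\sigma$ increases on $[0,1]$ and vanishes beyond $1$. Hence there is $u_0\in[0,1)$ such that $\rho\geq\sigma$ on $[u_0,1]$ and $\rho\leq\sigma$ elsewhere. Let $F_0$ be the affine function that agrees with $F$ at $u_0$ and $1$. By convexity, $(F-F_0)(\rho-\sigma)\leq0$ everywhere. Since $\int F_0(\rho-\sigma)=0$, the lemma follows.
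\end{proof}

\begin{Proposition}\label{cube}
Let $0<b_1\leq\dots\leq b_h$ have product $e$, and set $\beta(u)=\sum_ib_iu_i$. Let $w_1,\dots,w_r>0$ have sum $e$, and let $\varphi_j:\Omega\to\mathbb R_{\geq0}$ be concave and homogeneous, with
\[
\sum_jw_j\int_{\Omega_i}\exp(-\varphi_j)\leq b_1\cdots b_i\qquad\text{for }0\leq i\leq h-1 .
\]
Then
\begin{itemize}
\item[(a)] $\sum_jw_j\int_Cz^{\varphi_j}\leq e\int_Cz^{\beta}$ for $0<z<1$;
\item[(b)] $\sum_jw_j\int_C\varphi_j\geq e\int_C\beta$.
\end{itemize}
If equality holds in $($a$)$ for some $z$, or in $($b$)$, then $\varphi_j=\beta$ almost everywhere for every $j$.
\end{Proposition}

\begin{proof}
We treat both parts at once. For (a) put $\tau=-\log z$ and $g(\xi)=(\exp(\tau\xi)-1)/\tau$. For (b) put $\tau=0$ and $g(\xi)=\xi$. In both cases $g$ is increasing and convex, and $g(\xi)\geq\xi$. The function $\psi_j=\beta-\varphi_j$ is convex and homogeneous, hence subadditive. As $\varphi_j$ is non-negative and superadditive, $\psi_j(u)\geq-\varphi_j(1,\dots,1)|u|$. So all the expectations below exist in $(-\infty,\infty]$.

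Let $U$ be a random point of $C$ with density proportional to $\exp(-\tau\beta)$. Each of (a) and (b) is the statement
\begin{equation}\label{goal}
\sum_jw_j\,\E\,g(\psi_j(U))\leq0 .
\end{equation}
Let $X$ be a random point of $\Omega$, independent of $U$, with density $b_1\cdots b_h\exp(-\beta)$. All coordinates of $U$ and $X$ are independent. Set $c_i=b_i\,\E U_i$, so that $c_iX_i$ is exponentially distributed with the same mean as $U_i$. Since $a/(\exp(a)-1)$ decreases from $1$ to $0$ on $(0,\infty)$, formula \eqref{mean} gives
\[
0<c_1\leq\dots\leq c_h\qquad\text{and}\qquad\tau c_h<1 .
\]
Applying Lemma \ref{cx} to the convex function $g\circ\psi_j$, one coordinate at a time, we get
\begin{equation}\label{step1}
\E\,g(\psi_j(U))\leq\E\,g(\psi_j(c_1X_1,\dots,c_hX_h)).
\end{equation}

Put $c_0=0$ and $\theta_i=c_{i+1}-c_i\geq0$, and let $\pi_i:\Omega\to\Omega_i$ be the coordinate projection. Then $(c_1X_1,\dots,c_hX_h)=\sum_{i=0}^{h-1}\theta_i\pi_i(X)$, so
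\begin{equation}\label{step2}
\psi_j(c_1X_1,\dots,c_hX_h)\leq\sum_{i=0}^{h-1}\theta_i\psi_j(\pi_iX).
\end{equation}
Next, for all real numbers $\xi_0,\dots,\xi_{h-1}$,
\begin{equation}\label{step3}
g\Bigl(\sum_i\theta_i\xi_i\Bigr)\leq\sum_i\theta_i(\exp(\xi_i)-1),\quad\text{with equality only if }\xi_0=0 .
\end{equation}
For $\tau=0$ this follows from $\xi\leq\exp(\xi)-1$. For $\tau>0$ it is Jensen's inequality for $\exp$ at the points $\xi_0,\dots,\xi_{h-1},0$, with weights $\tau\theta_0,\dots,\tau\theta_{h-1},1-\tau c_h$. The statement on equality holds because $\theta_0$ and $1-\tau c_h$ are positive. Finally, by hypothesis,
\[
\sum_jw_j\,\E\exp(\psi_j(\pi_iX))=b_{i+1}\cdots b_h\sum_jw_j\int_{\Omega_i}\exp(-\varphi_j)\leq e=\sum_jw_j .
\]
Combining this with \eqref{step1}, \eqref{step2} and \eqref{step3}, where $\xi_i=\psi_j(\pi_iX)$, we obtain \eqref{goal}. All the expectations involved are thus finite. If equality holds in \eqref{goal}, then it holds almost surely in \eqref{step3} for every $j$. Hence $\psi_j(X)=0$ almost surely.
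\end{proof}

\section{Hilbert series and almost Cohen-Macaulayness of $\gr_\m(R)$}

We return to the notation of Section 2. Our first main result reverses the first inequality of \eqref{lower}, and detects numerically when $G$ is a complete intersection.

\begin{Theorem}\label{main}
Let $R$ be an equicharacteristic complete intersection of dimension $d$, codimension $h\geq1$ and multiplicity $e$. For every degree sequence $b_1,\dots,b_h$ of $R$,
\begin{itemize}
\item[(a)] $\displaystyle HS_R(z)\leq\frac{\prod_{i=1}^h(1-z^{b_i})}{(1-z)^{h+d}}$ for $0<z<1$;
\item[(b)] $\displaystyle e_1(R)\geq\frac e2\sum_{i=1}^h(b_i-1)$.
\end{itemize}
Moreover, the following are equivalent:
\begin{itemize}
\item[(i)] equality holds in $($a$)$ for some $z$;
\item[(ii)] equality holds in $($b$)$;
\item[(iii)] $G$ is a complete intersection of degrees $b_1,\dots,b_h$.
\end{itemize}
\end{Theorem}

\begin{proof}
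Take $J$ and $A=P_h$ as in Lemma \ref{spec}, so that $HS_A=HS_{R/J}$. We have
\begin{equation}\label{art}
HS_R(z)\leq\frac{HS_A(z)}{(1-z)^d},\qquad e_1(R)\geq e_1(A).
\end{equation}
The first inequality is Lemma \ref{cut}(a). The second is trivial if $d=0$. If $d>0$, it is the theorem of Huckaba and Marley that $e_1(R)\geq\sum_{j\geq1}\lambda((\m^j+J)/J)$, with equality if and only if $G$ is Cohen-Macaulay \cite[Theorem~4.7]{HM}. So equality in either part of \eqref{art} implies that $(1-z)^dHS_R(z)=HS_A(z)$ for all $z$.

Let $w_j$, $\varphi_j$ and $\Psi$ be as in Theorem \ref{concave}. By Lemma \ref{spec}(b), Proposition \ref{cube} applies to them. The functions $\Phi\leq\Psi$ are the distribution functions of two measures on $[0,\infty)$ with bounded support and total mass $e$. For such a distribution function $\Theta$, and $\tau=-\log z$,
\[
\int z^t\,d\Theta=\tau\int_0^\infty z^t\,\Theta(t)\,dt,\qquad\int t\,d\Theta=\int_0^\infty(e-\Theta(t))\,dt .
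\]
Using first $\Phi\leq\Psi$ and then Proposition \ref{cube}, we obtain
\begin{equation}\label{chain1}
HS_A(z)\frac{(1-z)^h}{\tau^h}=\int z^t\,d\Phi\leq\int z^t\,d\Psi\leq e\int_Cz^\beta=\frac{\prod_i(1-z^{b_i})}{\tau^h}
\end{equation}
and
\begin{equation}\label{chain2}
e_1(A)+\frac{eh}2=\int t\,d\Phi\geq\int t\,d\Psi\geq e\int_C\beta=\frac e2\sum_ib_i .
\end{equation}
Together with \eqref{art}, these prove (a) and (b).

If (iii) holds, then $(1-z)^dHS_R(z)=\prod_i(1+z+\dots+z^{b_i-1})$, which gives (i) and (ii). Conversely, assume (i) or (ii). Then $(1-z)^dHS_R(z)=HS_A(z)$ for all $z$, and equality holds throughout \eqref{chain1} for one $z$, or throughout \eqref{chain2}. In either case $\Phi=\Psi$ almost everywhere, and $\varphi_j=\beta$ almost everywhere for every $j$. Hence equality holds throughout \eqref{chain1} for all $z$. Lemma \ref{rigid} now gives (iii).
\end{proof}

The constant degree sequence gives bounds that involve only $d$, $h$ and $e$.

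\begin{Corollary}\label{const}
Let $R$ be as in Theorem \ref{main} and let $b=e^{1/h}$. Then
\[
HS_R(z)\leq\frac{(1-z^b)^h}{(1-z)^{h+d}}\quad(0<z<1),\qquad e_1(R)\geq\frac{he(b-1)}2\geq\frac{e\log_2e}2 .
\]
\end{Corollary}

\begin{proof}
Apply Proposition \ref{exist} and Theorem \ref{main}. By \eqref{lower} we have $b\geq2$, so $b-1\geq\log_2b$.
\end{proof}

Corollary \ref{const} does not extend to Gorenstein rings. An Artinian Gorenstein ring with Hilbert function $1,3,1$ has $e_1=5<\frac{15}2(5^{1/3}-1)$.

Recall that the \emph{index of nilpotency} of $\m$ with respect to a minimal reduction $J$ is $s_J(\m)=\min\{j\mid\m^{j+1}\subseteq J\}$.

\begin{Corollary}\label{nil}
Let $R$ be as in Theorem \ref{main}, with infinite residue field. Let $J$ be any minimal reduction of $\m$ and $s=s_J(\m)$. Then
\[
2^h\leq e\leq\Bigl(1+\frac sh\Bigr)^h\leq2^s .
\]
Moreover, $e=2^s$ if and only if $s=h$, and then $G$ is a complete intersection of quadrics.
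\end{Corollary}

\begin{proof}
The ring $A=R/J$ is an Artinian complete intersection of codimension $h$ and length $e$. Since $A$ is Gorenstein and $\m^jA\subseteq0:_A\m^{s+1-j}$, we have $\lambda(\m^jA)+\lambda(\m^{s+1-j}A)\leq e$. Summing over $1\leq j\leq s$ gives $2e_1(A)\leq se$. By Corollary \ref{const}, applied to $A$,
\[
s\geq h(e^{1/h}-1)\geq h .
\]
For $\xi\geq1$ one has $1+\xi\leq2^\xi$, with equality only at $\xi=1$. This proves the inequalities and the equivalence. The last assertion is the case of equality in \eqref{lower}.
\end{proof}

We can now prove the conjectures of Watanabe and Shibata. The bound on the index of nilpotency that we need comes from the method of Lipman and Teissier \cite{LT}; see \cite{HW} and \cite{Sh1} for related estimates.

\begin{Theorem}\label{wat}
Let $(R,\m)$ be the local ring at a closed point of a normal complex variety of dimension $d\geq1$. If $R$ is a log canonical complete intersection, then
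\[
e(R)\leq2^{\,d-\lceil\lct(\m)\rceil},
\]
with equality if and only if $R$ has embedding dimension $2d-\lceil\lct(\m)\rceil$. In particular, if $R$ is canonical, then $e(R)\leq2^{d-1}$.
\end{Theorem}

\begin{proof}
Set $c=\lct(\m)$. If $R$ is regular, then $c=d$ and the statement is clear. So assume $h\geq1$, whence $d\geq2$. Let $J=(x_1,\dots,x_d)$ be a minimal reduction of $\m$ and $s=s_J(\m)$. We first show that $s\leq d-c$. Suppose not.

Let $\pi:Y\to X=\operatorname{Spec}R$ be the normalized blowup of $\m$, and let $\eta$ generate $\omega_X$. The open sets $Y_i$ on which $x_i$ generates $\m\mathcal O_Y$ cover $Y$. For $f\in\m^s$ consider the rational form $f\eta/(x_1\cdots x_d)$ on $Y_1\cap\dots\cap Y_d$. It is regular away from the exceptional locus. Every exceptional prime divisor $E$ satisfies $\ord_E(\eta)+1\geq c\ord_E(\m)$, by the definition of $c$. So, if $E$ meets $Y_1\cap\dots\cap Y_d$, the order of our form along $E$ is at least
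\[
(s-d+c)\ord_E(\m)-1>-1 .
\]
As $Y$ is normal, the form is a section of $\omega_Y$ on $Y_1\cap\dots\cap Y_d$. It thus defines a \v Cech class in $H^{d-1}(Y,\omega_Y)$.

Over the punctured spectrum $V$ of $R$, both $\pi$ and the trace map $\mathbf R\pi_*\omega_Y\to\omega_X$ are isomorphisms. Hence the restriction map
\[
H^{d-1}(Y,\omega_Y)\longrightarrow H^{d-1}(V,\omega_X)\cong H^d_\m(R)
\]
factors through $H^{d-1}(X,\omega_X)=0$. So the class of $f/(x_1\cdots x_d)$ vanishes in $H^d_\m(R)$. Since $R$ is Cohen-Macaulay, $f\in J$. This gives $\m^s\subseteq J$, a contradiction.

Therefore $s\leq d-\lceil c\rceil$, and Corollary \ref{nil} yields
\[
2^h\leq e\leq2^s\leq2^{\,d-\lceil c\rceil}.
\]
If $h=d-\lceil c\rceil$, equality holds throughout. Conversely, if $e=2^{d-\lceil c\rceil}$, then $e=2^s$, so $h=s=d-\lceil c\rceil$. This proves the statement on equality, as the embedding dimension is $d+h$. Finally, $c>0$ if $R$ is canonical.
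\end{proof}

Watanabe's bound also holds in positive characteristic.

\begin{Corollary}
Let $R$ be an equicharacteristic pseudo-rational complete intersection of dimension $d\geq1$ with infinite residue field. Then $e(R)\leq2^{d-1}$, with equality if and only if $G$ is a complete intersection of $d-1$ quadrics.
\end{Corollary}

\begin{proof}
We may assume $R$ is not regular. By the Brian\c con-Skoda theorem of \cite{LT}, every minimal reduction of $\m$ contains $\m^d$. Apply Corollary \ref{nil} with $s\leq d-1$.
\end{proof}

Our second main result concerns complete intersections whose multiplicity is close to the lower bound in \eqref{lower}. The difference $e-a_1\cdots a_h$ was studied by means of Koszul homology in \cite{BS}. We interpret it as the degree of a ring linked to the extended Rees algebra of $\m$.

\begin{Theorem}\label{sally}
Let $R$ be an equicharacteristic complete intersection of dimension $d$, defined by equations $f_1,\dots,f_h$ of orders $a_1,\dots,a_h\geq2$.
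\begin{itemize}
\item[(a)] If $e\leq a_1\cdots a_h+1$, then $G$ is Cohen-Macaulay.
\item[(b)] If $e=a_1\cdots a_h+2$, then $\depth G\geq d-1$.
\end{itemize}
\end{Theorem}

\begin{proof}
Set $\varepsilon=e-a_1\cdots a_h$. We may assume $d\geq1$ and, by the discussion of \eqref{lower}, that $\varepsilon\in\{1,2\}$. In particular $h\geq2$. We use induction on $h$.

Let $R'=Q/(f_1,\dots,f_{h-1})$ and $\varepsilon'=e(R')-a_1\cdots a_{h-1}$. By Lemma \ref{cut}(b), $\varepsilon\geq a_h\varepsilon'$. If $\varepsilon'>0$, then $\varepsilon'=1$ and $e=a_he(R')$. In that case $\gr_\n(R')$ is Cohen-Macaulay by induction, and so is $G$ by Lemma \ref{cut}(c). We may therefore assume $\varepsilon'=0$. Then the initial forms $f_1^*,\dots,f_{h-1}^*$ are a regular sequence in $\gr_\n(Q)=k[Y_1,\dots,Y_n]$.

Let $S=Q[\n t,t^{-1}]$ and $u=t^{-1}$. This is a regular graded ring with $S/uS=k[Y]$ and $S_u=Q[t,t^{-1}]$. The ideal $(f_1t^{a_1},\dots,f_ht^{a_h})$ has height $h$, as one checks separately at the primes that contain $u$ and at those that do not. So
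\[
B=S/(f_1t^{a_1},\dots,f_ht^{a_h})
\]
is Gorenstein of dimension $d+1$. Let $T=0:_Bu^\infty$. Then $B/T=R[\m t,t^{-1}]$, and hence $\depth G=\depth B/T-1$. Depths are taken at the homogeneous maximal ideal.

A finite graded $B$-module $M$ killed by a power of $u$ has a finite filtration whose factors are finite graded $k[Y]$-modules. For such $M$ set
\[
\deg M=\lim_{z\to1}(1-z)^{d+1}\sum_j\lambda(M_j)z^j=\sum_\p\lambda(M_\p)\deg B/\p ,
\]
where $\p$ runs over the minimal primes of $B$ that contain $u$.

\begin{Claim}\label{C2}
One has $\deg T=\varepsilon$.
\end{Claim}

The Koszul complex of $f_1^*,\dots,f_h^*$ over $k[Y]$ computes $\operatorname{Tor}^S(B,S/uS)$. Its Euler characteristic in degree $j$ is therefore the length of the cokernel of $u:B_{j+1}\to B_j$ minus the length of the kernel. Since $u$ is regular on $B/T$, this equals $HF_R(j)+\lambda(T_j)-\lambda(T_{j+1})$. Thus
\[
HS_R(z)=\frac{\prod_i(1-z^{a_i})}{(1-z)^n}+\frac{1-z}z\sum_j\lambda(T_j)z^j .
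\]
Multiplying by $(1-z)^d$ and letting $z\to1$ proves the claim.

Set $Z=B/(0:_BT)$. Since $0:_BT$ contains a power of $u$, we have $T=0:_B(0:_BT)=\Hom_B(Z,B)$. So $Z$ and $B/T$ are linked. The ring $Z$ embeds in a finite direct sum of copies of $T$. Hence its associated primes are minimal primes $\p$ of $B$ containing $u$. At each such prime $Z_\p=B_\p=T_\p$. By Claim \ref{C2}, $\deg Z=\varepsilon$.

(a) If $\varepsilon=1$, then $Z$ is a quotient of $k[Y]$ by a homogeneous prime of degree one, so it is a polynomial ring. The Cohen-Macaulay property is preserved by linkage \cite{PS}. Hence $B/T$ and $G$ are Cohen-Macaulay.

(b) Let $\varepsilon=2$. It suffices to show that $T$ is a maximal Cohen-Macaulay $B$-module, for then $\depth B/T\geq d$. Suppose first that $Z$ is a domain. Since $k$ is algebraically closed, $Z$ is then a quadric hypersurface. So $Z$ and its dual $T$ are maximal Cohen-Macaulay.

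Otherwise $Z$ has a minimal prime $\p$ of degree one, and there is an exact sequence
\[
0\longrightarrow L\longrightarrow Z\longrightarrow B/\p\longrightarrow0
\]
with $\deg L=1$. The module $L$ has a single associated prime $\p'$, which has degree one, and $\lambda(L_{\p'})=1$. Hence $L$ is torsion-free of rank one over the polynomial ring $W=B/\p'$. As $B/\p$ is maximal Cohen-Macaulay over the Gorenstein ring $B$, dualizing gives an exact sequence
\[
0\longrightarrow\Hom_B(B/\p,B)\longrightarrow T\longrightarrow\Hom_B(L,B)\longrightarrow0
\]
whose first term is maximal Cohen-Macaulay. Since $\Hom_B(W,B)\cong W$, the last term is isomorphic to $\Hom_W(L,W)$. This is a reflexive module of rank one over a polynomial ring, so it is free. Therefore $T$ is maximal Cohen-Macaulay.
\end{proof}

In Example \ref{ex} one has $e=a_1a_2+2$ and $\depth G=d-1$. So the bound on $e$ in (a) and the bound on the depth in (b) are both sharp. Since every $a_i$ is at least $2$, Theorem \ref{sally} also has a form that does not refer to the equations.

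\begin{Corollary}
Let $R$ be an equicharacteristic complete intersection of dimension $d$ and codimension $h$. If $e(R)\leq2^h+1$, then $\gr_\m(R)$ is Cohen-Macaulay. If $e(R)=2^h+2$, then $\depth\gr_\m(R)\geq d-1$. \qed
\end{Corollary}

\end{document}
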